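# Kodaira dimension of the variety of torsion points of plane curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Kodaira dimension of the moduli space of smooth plane curves of large degree $d$ equipped with a point of order $\ell$ in the Jacobian. For $\ell=2$, as for theta-characteristics, symmetric determinants show that its components are unirational. We prove that for every $\ell\ge3$ they are of general type, as soon as $d$ exceeds an absolute constant. The same holds for any finite subgroup of the Jacobian of order at least 3. The pluricanonical forms are built from the determinant of cohomology. They extend to a smooth model because of an inequality between the log discrepancy, the discriminant and the Hodge bundle. This inequality is valid along all semi-stable degenerations, non-reduced ones included.

## 1. Introduction

The variety $\Theta(d)$ of theta-characteristics of plane curves of degree $d$, whose Picard group was computed by Sorger [18], is generically finite over the space of curves. Its degree is $2^{2g}$, where $g=(d-1)(d-2)/2$. Its components are nevertheless unirational, because a theta-characteristic is the cokernel of a symmetric matrix of forms (Dixon [10], Catanese [7]). Points of order two are parametrized in the same way ([5], §4). We show that in large degree no other torsion points can be parametrized, by matrices or otherwise.

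For a finite abelian group $A$, let $M(d,A)$ be the moduli space of pairs formed by a smooth plane curve $C$ of degree $d$ and an embedding $A\hookrightarrow\operatorname{Pic}^0(C)$, up to projective equivalence.

**Theorem 1.1.** *There is an integer $d_0$ with the following property. Let $d\ge d_0$ and let $A$ be any finite abelian group. The irreducible components of $M(d,A)$ are unirational if $|A|\le2$, and of general type if $|A|\ge3$.*

**Corollary 1.2.** *Let $d\ge d_0$ and $\ell\ge3$. No rational curve passes through a general point of the moduli space of plane curves of degree $d$ with a point of order $\ell$. The Galois closure of the covering defined by $\Theta(d)$ is, modulo $\mathrm{PGL}_3$, of general type.*

Some bound on $d$ is needed, since $M(4,\mathbb Z/3)$ is rational (Bauer–Catanese [3]). The constant $d_0$ given by the proof is very large, and we have not tried to lower it.

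For coverings of the full moduli space of curves, results of this kind are due to Farkas–Ludwig [12] and Chiodo–Eisenbud–Farkas–Schreyer [8]. Following Harris–Mumford [14], they use a compactification with quotient singularities. Here the normalization of the space of curves in the covering lies over curves with arbitrary singularities, and we work instead with one valuation at a time.

To a divisorial valuation we attach in §2 a semi-stable limit curve $\bar C$ and three numbers: the log discrepancy $a$, the order $\delta$ of the discriminant, and the colength $h$ of the Hodge bundle in the space of forms of degree $d-3$. Put $\varepsilon_d=3/d+20/d^2$.

**Theorem 1.3.** *Let $d$ be large. For every divisorial valuation of a finite extension of the function field of the moduli space of plane curves of degree $d$, we have*
$$a\ \ge\ (1+\varepsilon_d)\Big(\frac\delta2-2h\Big)+1,$$
*except possibly when the valuation is untwisted (§2.1) and $\bar C$ has at most two nodes and no other singularity.*

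The term $3/d$ is exactly what is needed to overcome the negativity of the canonical class of $\mathbb P^2$. It is also the source of the difficulty: at an ordinary point of large multiplicity $m$, both sides are $m^3/6$ to first order. Related comparisons between the Hodge bundle, the discriminant and semi-stability appear in Enokizono [11] and Mordant [16].

We bound $a$ from below by examining

- the motion of the ramification points of a projection (§3). Here we use a maximal isotropic subspace, as in Mumford's proof of the invariance of parity [17].
- the periods of the form $y\,dx$ (§4). This argument is modelled on Varchenko's bound for the codimension of the $\mu$-constant stratum [19].

The two estimates are combined in §5, and the pluricanonical forms are constructed in §6.

*Notation.* We work over $\mathbb C$. The space of ternary forms of degree $d$ is $S$, and $\Delta$ is the discriminant. We consider fields $K=\kappa((t))$, with $\kappa$ algebraically closed and $t=\pi^{1/N}$. The ring of integers is $O$, and the valuation satisfies $v(\pi)=1$. We enlarge $N$ freely. Lengths and intersection numbers are divided by $N$, and a bar denotes reduction modulo $t$.

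If $W\subset H$ are lattices and $z\ge0$, we write $W_z$ for the image of $\pi^{-z}W\cap H$ in $H\otimes\kappa$. Then
$$\operatorname{length}(H/W)=\int_0^\infty\operatorname{codim}W_z\,dz.\tag{1.1}$$

## 2. Degenerations of plane curves and their invariants

### 2.1. The semi-stable equation

Let $Y$ be a variety generically finite and dominant over the moduli space of plane curves. Let $v$ be a divisorial valuation of $\mathbb C(Y)$, with uniformizer $\pi$, and let $\kappa$ be an algebraic closure of its residue field.

There are an equation $f_0$ of the generic curve over $\kappa((\pi))$ and rational numbers $w_i$ such that
$$f=f_0(\pi^{w_0}x_0,\pi^{w_1}x_1,\pi^{w_2}x_2)$$
has coefficients in $O$ and semi-stable reduction $\bar f$. Indeed, semi-stable reduction exists over a finite extension. It occurs at the points of the building of $\mathrm{PGL}_3$ where the order of $\Delta$ on a primitive equation is minimal. These points form a convex Galois-stable set, which therefore meets the building over $\kappa((\pi))$.

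We call $v$ *untwisted* if the differences $w_i-w_j$ are integers. In that case we can take $f=f_0$.

Let $C$ and $\bar C$ be the curves of $f$ and $\bar f$. By the Hilbert–Mumford criterion, the points of $\bar C$ have multiplicity at most $2d/3$, and its lines have multiplicity at most $d/3$.

We now compose $f$ with a generic matrix, whose entries we adjoin to $\kappa$. The affine coordinates $x,y$ and the line at infinity $\ell_\infty$ are then general.

### 2.2. The tangent lattice and the Hodge lattice

Let $\mathcal T$ be the $O$-module generated by $\pi\partial_\pi$ and the $\mathbb C$-derivations of $\kappa$. Put
$$W=\{\partial f:\ \partial\in\mathcal T\}\subset S\otimes O.$$
This is a lattice containing $\mathfrak{gl}_3\cdot f$. We define $a$ as its colength, and we put
$$\delta=v(\Delta(f)),\qquad b=\frac\delta2-2h,$$
with $h$ defined as follows.

Let $\mathcal C$ be a regular model of $C$ with reduced nodal special fibre, on which the embedding extends to a morphism $\varphi:\mathcal C\to\mathbb P^2$. Let $\omega$ be its relative dualizing sheaf and $L=\varphi^*\mathcal O(1)$. Adjunction gives $\omega=L^{d-3}(-J)$, where $J$ is an effective vertical divisor. The number $\beta=L\cdot J$ is the valuation of the discriminant of $f$ on a general line. It vanishes exactly when $\bar C$ is reduced.

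Put $H_k=H^0(\mathcal C,\omega\otimes L^k)$. Then $h$ is the colength of $H_0$ in the forms of degree $d-3$. The cokernel of $\varphi_*\omega$ in the dualizing sheaf of $\{f=0\}$ has Hilbert polynomial $h+k\beta/2$, and $H^1(\omega\otimes L^k)=0$ for $k\ge1$. Hence $H_3$ has colength $h+3\beta/2$ in $(S\otimes O)/Of$.

A derivation $\partial\in\mathcal T$ lifts locally to a logarithmic derivation of $\mathcal C$, and
$$\alpha_\partial:=\partial f\,\frac{dx}{f_y}=\partial x\,dy-\partial y\,dx.\tag{2.1}$$
So $W/Of\subset H_3$. We call $\gamma$ the colength of this inclusion. Thus
$$a=h+\tfrac32\beta+\gamma,\tag{2.2}$$
and our task is to bound $\gamma$ from below.

### 2.3. The pieces of the projection

We use the description of models by skeleta [2].

For irrational $z>0$, a *piece of level $z$* is a connected component of the inverse image in $C^{\rm an}$ of a disc $\{v(x-x_0)\ge z\}$, with $x_0$ integral. A piece has a genus $g'$ and $\nu$ ends, along which $x$ has degrees $e_1,\dots,e_\nu$. It contains $2g'-2+\nu+\sum e_j$ ramification points. Its *rank* is $\rho=g'+\nu-1$.

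A piece is *essential* unless it is a disc of degree at most 4. For a function $\psi$ of pieces we write
$$\langle\psi\rangle=\int_0^\infty\ \sum_{\text{essential pieces of level }z}\psi\ dz .$$

Let $\Gamma$ be the closure of the set of boundary points of essential pieces, together with the points over the Gauss point. It is a finite graph, and its complement is a disjoint union of open discs on which $x$ has degree at most 4.

From now on $\mathcal C$ is the model with skeleton $\Gamma$. The level defines an effective vertical divisor $Z$, with $L\cdot Z=0$. Along an edge on which $x$ has degree $e$, the level has slope $e$. We take $N$ so large that $Z/2$ is integral at the vertices of $\Gamma$. Among the vertices we count the points where a disc of degree at least 2 is attached.

Let $\delta'$ be the total length of $\Gamma$ and put $E=-Z^2$. Then
$$\omega\cdot Z=\langle 2g'-2+\nu\rangle,\qquad E=\Big\langle\sum e_j\Big\rangle,\qquad \delta'=\Big\langle\sum 1/e_j\Big\rangle.\tag{2.3}$$
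We also put $I=\langle\rho\rangle$.

The form $dx$ is a section of $\omega\otimes L^2(-Z)$. Its divisor $R$ is horizontal and avoids the nodes, and $R\cdot Z=\omega\cdot Z+E$.

Moreover $|dy|\le|dx|$ along $\Gamma$. To see this, fix a model on which the Gauss map is a morphism, before choosing the coordinates. On that model the ramification divisor is the inverse image of a general line of the dual plane, so it is étale over $O$. Each residue disc then contains at most one ramification point. Hence $\Gamma$ lies in the skeleton of that model, where $|dx|$ is maximal by genericity.

It follows that $d\varphi$ is a section of $\varphi^*T_{\mathbb P^2}\otimes\omega(-Z)$ with a finite scheme of zeros. Let $q$ be the length of this scheme.

**Lemma 2.1.** *Let $U$ be a union of components of positive level. Suppose that every connected component of the complementary curve contains a component of level $0$. Then $H_k\otimes\kappa\to H^0(U,\omega|_U)$ is surjective for $k\ge1$. This applies to the union $U_z$ of the components of level $>z$, and $h^0(U_z,\omega|_{U_z})$ is the sum of the ranks of the pieces of level $z$.*

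*Proof.* If $V$ is the complementary curve, $H^1(V,\omega_V\otimes L^k)$ is dual to $H^0(V,L^{-k})$, which is zero. From any point of $\Gamma$ there is a path to level 0 along which the level decreases. Finally, a connected nodal curve of arithmetic genus $g'$ carries $g'+\nu-1$ forms with simple poles at $\nu$ given points. ∎

### 2.4. Two formulas for the discriminant

**Lemma 2.2.** *Put $j=2(d-3)\beta-J^2$. Then*
$$\delta=\delta'+12h-j,\qquad \delta=2\,\omega\cdot Z+E+q+j+3\beta.$$

*Proof.* All these numbers depend only on a finite jet of $f$. Replace $f$ by a general polynomial in $t$ of large degree $n$ with the same jet. We obtain a surface fibred over $\mathbb P^1$. Each of its other singular fibres has one node, at which the surface is smooth and $d\varphi$ has a simple zero.

Suppose $N=1$, as we may by homogeneity. The discriminant has degree $3(d-1)^2n$ and the Hodge bundle has degree $gn-h$. Also
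$$\omega^2=3(d-1)(d-3)n-j,\qquad \omega\cdot L=(2d-3)n-\beta,\qquad L^2=n.$$
The first equality is now Noether's formula. The second says that the number of zeros of $d\varphi$ is $3L^2+3L\cdot\omega+(\omega-Z)^2$. ∎

Put
$$\Xi=\omega\cdot Z+\tfrac12(E+\delta'+q),\qquad \Phi=\delta-(d-1)\beta.$$
By (2.3) we have $\Xi\ge0$. Adding the two formulas gives $\delta=6h+\Xi+\frac32\beta$. With (2.2), this yields
$$a-b=\gamma+\frac34\beta-\frac\Xi2,\qquad \frac{3b}d=\frac{\Phi}{2d}+\frac\beta2+\frac{\Xi+\beta}d.\tag{2.4}$$
We bound $\Xi$ in §3 and $\Phi$ in §4.

## 3. The ramification points

Put $\sigma(e)=(e^2+4e-4)/8e$ for even $e$, and $\sigma(e)=(e^2+4e-5)/8e$ for odd $e$. The values for $e=1,2,3,4$ are $0,\frac12,\frac23,\frac78$, and $\sigma(e)\ge1$ for $e\ge5$.

A *collar* is a piece with $g'=0$, $\nu=2$ and $e_1=e_2=1$. Put $p=0$ for a collar, and $p=\max(0,1-\sum\sigma(e_j))$ for any other essential piece. Inspection of the ranks 0 and 1 shows that
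$$p\le\min(1,\rho/2).\tag{3.1}$$
The aim of this section is the following estimate.

**Proposition 3.1.** *We have $\gamma\ge\Xi-\langle p\rangle$.*

### 3.1. A quadratic space

The space $Q=H^0(R,\omega\otimes L)\otimes K$ carries the non-degenerate symmetric form
$$(\alpha,\alpha')=\sum_R\operatorname{Res}\frac{\alpha\alpha'}{dx}.$$
The space $\Lambda=H_1\otimes K$ injects into $Q$, has half its dimension, and is isotropic by the residue theorem. The lattice $\mathcal S_0=H^0(R,\omega\otimes L(-Z/2))$ is self-dual.

For a lattice $\mathcal D$ of $Q$ or of $\Lambda$, let $\operatorname{col}(\mathcal D)$ be the colength of $\Lambda\cap\mathcal D$ relative to $H_1$. It may be negative.

**Lemma 3.2.** *Let $\mathcal S=\bigoplus\mathcal S_i$ be an orthogonal decomposition of a self-dual lattice of $Q$, and let $\mathcal D=\bigoplus\pi^{u_i}\mathcal S_i$. Then*
$$\operatorname{col}(\mathcal D)\ge\operatorname{col}(\mathcal S)+\tfrac12\sum u_i\operatorname{rk}\mathcal S_i.$$

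*Proof.* After scaling we may assume $u_i\ge0$. The space $(\Lambda\cap\mathcal D)_z$ is isotropic in the non-degenerate space $\bigoplus_{u_i\le z}\bar{\mathcal S}_i$. So its dimension is at most $\frac12\sum_{u_i\le z}\operatorname{rk}\mathcal S_i$. Apply (1.1) to $\Lambda\cap\mathcal D\subset\Lambda\cap\mathcal S$. ∎

We call $\sum u_i\operatorname{rk}\mathcal S_i$ the *weight* of $\mathcal D$ over $\mathcal S$.

### 3.2. The local conditions

Let $\mathcal T'\subset\mathcal T$ be defined by the conditions $v(\partial x_0)\ge z$, for all discs $\{v(x-x_0)\ge z\}$ lying under an essential piece that is not a collar. These discs form a tree, and the colength of $\mathcal T'$ is at most the length of this tree. Let $D$ be the total range of levels occupied by collars, counted with multiplicity. Then
$$\operatorname{length}(\mathcal T/\mathcal T')\le\langle1\rangle-D.\tag{3.2}$$

Let $\partial\in\mathcal T'$. By (2.1), the restriction of $\alpha_\partial$ to $R$ is $\partial x\,dy$. We describe it block by block.

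*Small discs.* Consider an open disc of degree $e\in\{2,3,4\}$, attached to $\Gamma$ at a vertex of level $z$ that does not lie in a collar. Let $q_0$ be its contribution to $q$.

**Lemma 3.3.** *The restrictions of the $\alpha_\partial$ to this block lie in a lattice whose weight over $\mathcal S_0$ is at least $\frac32(e-1)z+q_0$.*

*Proof.* Translate $x$ and $y$ and divide them by $\pi^z$. They become elements of the ring $\mathcal B=O[[s]]$ of the disc, which is free of rank $e$ over $\mathcal A=O[[x]]$. As $\partial\in\mathcal T'$, this extracts a factor $\pi^{2z}$ from $\partial x\,dy$, that is, a factor $\pi^{3z/2}$ relative to $\mathcal S_0$.

Write $y=y_0(x)+\pi^{u}y_1$, with $y_1(0)=0$ and $\bar y_1\notin\kappa[[x]]$. We claim that $\bar y_1$ has order 1 in $s$, or else $e=4$ and the order is 2. This is a small case of the argument of Abhyankar–Moh [1].

Since $C$ is embedded, $y_1$ generates $\mathcal B\otimes K$ over $\mathcal A\otimes K$. Consider a basis of this module made of elements of $\mathcal B$ that are independent modulo $t$. It is an $\mathcal A$-basis of $\mathcal B$, because its determinant is a unit of $\mathcal A\otimes K$ that is not divisible by $t$.

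If $\bar y_1$ generates $\kappa((s))$ over $\kappa((x))$, we get $\kappa[[s]]=\kappa[[x]][\bar y_1]$, and the order is 1.

Otherwise $e=4$, and the characteristic polynomial of $y_1$ has the form $F^2-r$, with $F$ monic of degree 2, $\deg r\le1$ and $\bar r=0$. Write $F(y_1)=\pi^{c}y_2$ with $\bar y_2\ne0$. If $\bar y_2$ belonged to $\kappa((x))(\bar y_1)$, Hensel's lemma would give a root of $F^2-r$ in a quadratic extension of the $t$-adic completion of $\operatorname{Frac}\mathcal A$. This is impossible, since the polynomial is irreducible over that completion. Hence $1,y_1,y_2,y_1y_2$ is an $\mathcal A$-basis of $\mathcal B$. So $\kappa[[x]][\bar y_1]$ is the valuation ring of the intermediate field, and the order is 2.

If the order is 1, then $q_0=(e-1)u$, and the factor $\pi^u$ in $dy|_R$ gives the result.

If the order is 2, choose $s$ so that $y_1=s^2$ up to a constant, and lift $\partial$ so that $\partial s=0$. The odd part of $x$ is $s\pi^{u'}$ times a unit, because $(x,y_1)$ is an embedding. Thus $q_0=3u+u'$. On $R$, and modulo $\pi^{u'}$, the form $\partial x\,dy_1$ is a constant multiple of $s\,ds$. This vector is not isotropic modulo $t$. The lattice $\pi^u\big(O\,s\,ds\oplus\pi^{u'}(s\,ds)^\perp\big)$ has weight $3u+2u'\ge q_0$. ∎

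*Collars.* Consider a maximal family of nested collars, of levels $z_0<z<z_1$. Put $\tau=z_1-z_0$, and let $q_0$ be its contribution to $q$. Its two ramification points lie over a rational component of level $z_1$, which we call the *bridge*.

The family has an equation $w^2=\xi^2-1$, where $\xi$ is an affine function of $x$. The corresponding block of $\mathcal S_0$ is a hyperbolic plane with isotropic basis
$$n=\pi^{z_1/2}\,\xi\,d\xi/w,\qquad n'=\pi^{z_1/2}\,d\xi/w.$$

We have $y=y_0(\xi)+c(\xi)w$. Since $C$ is embedded, $c$ has no zero on the disc $v(\xi)>-\tau$. So on $R$ the function $c$ is a constant of valuation $z_1+q_0/2$, times an element of $1+\pi^\tau\mathcal O_R$. Also $\partial x\in\pi^{z_0}(O+\pi^\tau\mathcal O_R)$. Therefore $\alpha_\partial$ restricts to an element of
$$\pi^{(3z_1+q_0-\tau)/2}\big(O\,\pi^{-\tau/2}n\oplus O\,\pi^{\tau/2}n'\big).$$

Let $\mathcal S$ be the self-dual lattice obtained from $\mathcal S_0$ by replacing each basis $(n,n')$ by $(\pi^{-\tau/2}n,\pi^{\tau/2}n')$. We have shown that the restrictions of the $\alpha_\partial$, for $\partial\in\mathcal T'$, lie in a lattice $\mathcal D$ whose weight over $\mathcal S$ is at least
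$$\tfrac32(\omega\cdot Z+E)+q-D.\tag{3.3}$$

### 3.3. The self-dual lattice

**Lemma 3.4.** *We have $\operatorname{col}(\mathcal S)\ge I-\chi+D/2$, where*
$$\chi=\frac{\omega\cdot Z}4+\frac E8+\frac18\Big\langle\sum_{e_j\text{ odd}}1/e_j\Big\rangle.$$

*Proof.* Let $Z^+$ and $Z^-$ be $Z/2$ rounded up and down, and put $M^\pm=\omega\otimes L(-Z^\pm)$. By Riemann–Roch, the Euler characteristic of $\omega\otimes L$ on $Z^+$ is $\frac12(\omega-Z^+)\cdot Z^+=\chi$. So $H^1(M^+)$ has length $\chi-\operatorname{col}H^0(M^+)$.

The sheaf $M^+(-R)$ is the Serre dual of $M^-$. Consider the exact sequence
$$H^0(M^+)\to\mathcal S_0\to H^1(M^+(-R))\to H^1(M^+)\to0.$$
It shows that the image of $\mathcal S_0$ in $Q/\Lambda=\Lambda^*$ lies in the dual lattice $H^0(M^-)^*$, with colength at most $\chi-\operatorname{col}H^0(M^+)$.

Impose the conditions $v((\alpha,n))\ge\tau/2$ at all bridges. They define sublattices $\mathcal S'\subset\mathcal S_0$ and $\Lambda^\pm\subset H^0(M^\pm)$. The lattice $\mathcal S'$ has colength $D/2$ in $\mathcal S_0$. Hence its image has colength at most $\chi+D/2-\operatorname{col}\Lambda^+$ in $H^0(M^-)^*$.

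Adjoining the vectors $\pi^{-\tau/2}n$ turns $\mathcal S'$ into $\mathcal S$ and $H^0(M^-)^*$ into $(\Lambda^-)^*$, without increasing this colength. The image of $\mathcal S$ is $(\Lambda\cap\mathcal S)^*$, by self-duality. Thus
$$\operatorname{col}\mathcal S\ge\operatorname{col}\Lambda^++\operatorname{col}\Lambda^--\chi-D/2.$$

An element of $\Lambda^\pm_z\subset H_1\otimes\kappa$ vanishes on the components where $Z^\pm>z$. It also vanishes on the bridges with $z_1\le2z<z_1+\tau$. Indeed, its restriction to such a bridge is a multiple of $d\xi/w$, and the pairing with $n$ detects this multiple. Lemma 2.1 and (1.1) give $\operatorname{col}\Lambda^\pm\ge(I+D)/2$. ∎

### 3.4. End of the proof of Proposition 3.1

Embed $H_1$ in $H_3$ by the square of the equation of $\ell_\infty$. The lattice $\{\alpha_\partial:\partial\in\mathcal T'\}$ meets $H_1$ inside $\Lambda\cap\mathcal D$, so its colength in $H_3$ is at least $\operatorname{col}\mathcal D$.

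By Lemmas 3.2 and 3.4, together with (3.3) and (2.3),
$$\operatorname{col}\mathcal D\ \ge\ I-\chi+\tfrac34(\omega\cdot Z+E)+\tfrac12q\ =\ \Xi+\Big\langle\sum\sigma(e_j)\Big\rangle.$$
Subtracting (3.2) gives $\gamma\ge\Xi-\langle p\rangle$. ∎

## 4. The periods of $y\,dx$

Call a disc of the $x$-line *big* if it contains at least $d^2/100$ branch points. Let $B$ be the integral over $z>0$ of the number of branch points contained in big discs of level $z$.

**Proposition 4.1.** *For large $d$ we have $\gamma\ge2I$ and*
$$\frac\Phi{2d}\le0.999\Big(\frac{3\gamma}8+\frac B8+\frac\beta4\Big).$$

### 4.1. The order of a cycle

All our data can be chosen algebraic over a function field. They then spread over a polydisc with coordinates $(t,s)$, centred at a general point of $\{t=0\}$.

For a flat family of classes $\zeta\in H_1(C_{t,s}\smallsetminus\ell_\infty,\mathbb R)$, the period $\int_\zeta y\,dx$ has the form $P_0+P_1\log t$, with $P_0$ and $P_1$ holomorphic. The *order* of $\zeta$ is $\min(v(P_0),v(P_1))$. Let $V_z$ be the real vector space of classes of order $>z$.

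We have $\partial\int_\zeta y\,dx=-\int_\zeta\alpha_\partial$, and the derivations in $\mathcal T$ do not lower orders. Hence:

$(*)$ *The elements of $(W/Of)_z\subset H_3\otimes\kappa$ have zero limit periods on $V_z$, both the constant term and the coefficient of $\log t$.*

**Lemma 4.2.** *We have $\gamma\ge2I$ and $\gamma\ge\frac12\int_0^\infty\dim V_z\,dz$.*

*Proof.* On a component of level $z$, the forms $dx$ and $dy$ are divisible by $\pi^z$. So a cycle drawn on this component, away from the nodes, has order at least $2z$. By $(*)$, an element of $(W/Of)_{2z}$ has neither residues nor periods on the components of $U_z$. It therefore vanishes on $U_z$. Lemma 2.1 and (1.1) give the first inequality.

The subspace $H_1\otimes\kappa$ gives the step $F^1$ of the nilpotent orbit of $H^1(C_{t,s}\smallsetminus\ell_\infty)$. For small $t$, this subspace and its conjugate span the cohomology. Since $V_z$ is real, $F^1$ restricts to it with rank at least $\frac12\dim V_z$. Now apply $(*)$ and (1.1). ∎

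### 4.2. Cycles bounding a small area

Fix a log resolution of $\{tf=0\}\subset\mathbb P^2_O$, chosen before the coordinates and trivial over $K$. Let $w$ be the valuation of one of its vertical divisors, normalized by $w(\pi)=1$. Let $A(w)$ be its log discrepancy for the pair formed by $\mathbb P^2_O$ and its special fibre.

For $c>0$, let $N_c$ be the set of points of $\mathbb P^2\smallsetminus\ell_\infty$ where the Fubini–Study norm of $f_{t,s}$ is at most a constant times $|\pi|^c$.

**Lemma 4.3.** *Let $0<\lambda<1$ and $\mu\ge0$. Suppose that $A(w)\ge\lambda w(f)-\mu$ for all these $w$. Then a class that bounds in $N_c$ has order at least $\lambda c-\mu$. Moreover $\gamma\ge\frac12(\lambda\Phi-\mu d^2)$.*

*Proof.* Fix a very general $s$ and take $t>0$. The line $\ell_\infty$ is transverse to all strata of the resolution. So chains can be pushed into a fixed bounded region, at the cost of changing the constant in $N_c$. By Hardt triviality, we can choose a subanalytic family of 2-chains bounding the class. The period is the integral of $dx\wedge dy$ over these chains, up to sign.

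In a chart of the resolution, $dx\wedge dy$ is a monomial times a relative logarithmic form. By hypothesis, on $N_c$ this monomial is $O(|\pi|^{\lambda c-\mu})$ times positive powers of the horizontal coordinates. A subanalytic family projects with bounded multiplicity to the planes of the variables $\log|z_i|$ and $\arg z_j$. Hence the integral is $O(|\pi|^{\lambda c-\mu}\log^2t)$. This proves the first assertion.

The polynomial $f(x,y)$ has a square-free leading form, so it is tame. The vanishing cycles of its $(d-1)^2$ critical points $P_i$, counted with multiplicity, form a basis of $H_1(C\smallsetminus\ell_\infty)$ [6]. Those with $v(f(P_i))>c$ can be chosen to bound in $N_c$.

Poisson's formula for the resultant gives
$$\Delta(f)=\text{const}\cdot\operatorname{Disc}(f|_{\ell_\infty})^{d-1}\prod f(P_i),$$
so that $\sum v(f(P_i))=\Phi$. The second assertion now follows from Lemma 4.2. ∎

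### 4.3. Consequences of semi-stability

**Lemma 4.4.** *For large $d$, every $w$ as above satisfies*
$$\frac{w(f)}d\le0.999\Big(\frac38A(w)+\frac B{4d^2}+\frac\beta{2d^2}\Big).$$

*Proof.* We may assume $w(f)>0$. The restriction of $w$ to $K(x)$ is given by a disc $\{v(x-x_0)\ge r\}$. Over it, $w$ is given by a disc of some level $u$ in $y$. Then $A(w)=r+u$.

Let $y_1,\dots,y_d$ be the roots of $f$ in $y$. For $0<z<u$, let $k(z)$ be the number of roots with $w(y-y_i)\ge z$. Then
$$w(f)=\int_0^uk,\qquad \int_0^uk^2\ge d\,w(f)-\frac{d^2u}4.\tag{4.1}$$
Let $o$ be the centre of $w$, or a general point of the centre if it is a curve. In the second case $r=0$. We establish three bounds.

(i) *We have $w(f)/d\le u/2+r/6$.*

Let $l$ be the vertical line through $o$. It is a general line through this point. By inversion of adjunction, it suffices to prove that $(\mathbb P^2,\frac2d\bar C+\frac23l)$ is log canonical at $o$, since this gives $r+u\ge\frac2dw(f)+\frac23r$.

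Log canonicity can be tested on the valuations $w'$ that are monomial, with weights $(1,n)$ and $n\ge1$, in some analytic coordinates ([15], Theorem 6.40).

If $w'(l)>1$, then $w'(\bar f)$ is the multiplicity of $\bar C$, which is at most $2d/3$, and $w'(l)\le n$.

Suppose $w'(l)=1$. For $n\le2$, the valuation $w'$ is monomial in linear coordinates, and Hilbert–Mumford gives $w'(\bar f)\le d(1+n)/3$. For $n\ge2$, comparison with the weights $(1,2)$ gives $w'(\bar f)\le nd/2$.

In every case $\frac2dw'(\bar f)+\frac23w'(l)\le1+n$.

(ii) *We have $(1-\frac1d)\,w(f)/d\le u/4+\beta/d^2+B/2d^2+0.505\,r$.*

The discriminant of $f$ in $y$ has valuation at least $\int k(k-1)$ at $w$. This valuation also equals $\beta+\int_0^rn(z)\,dz$, where $n(z)$ is the number of branch points in the disc of level $z$ about $x_0$. The last integral is at most $d^2r$, and also at most $B+d^2r/100$. Take the mean of these two bounds and use (4.1).

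(iii) *We have $w(f)/d\le(\frac14+\frac19+\frac1{2d})u+\beta/2d^2+r$.*

Consider only the roots that specialize to $o$. Form the sum $\sum_{i,j}\min(u,v(y_i-y_j))$, as a function of the disc of level $z$ about $x_0$. At $z=r$ it is at least $\int k^2$.

This sum is the valuation of $\prod(y_i-y_j+c)$, for a general constant $c$ of valuation $u$. That function has at most $d^2$ zeros, by Bézout's theorem for $C$ and its translate. So the sum grows by at most $d^2r$ between the levels 0 and $r$.

At the Gauss point, for $0<z<u$, group all $d$ roots into the classes of the relation $v(y_i-y_j)\ge z$. Let $T(z)$ be the sum of the squares of the sizes of the classes. Let $T_o(z)$ be the same sum over the classes that lie over a branch of $\bar C$ through $o$. Our sum at level 0 is $\int_0^uT_o$, while $\int_0^uT\le\beta+du$.

A class over a conic through $o$ has a Galois conjugate over the other sheet of that conic, and this conjugate is not counted in $T_o$. The other classes counted in $T_o$ have size at most $d/3$, and total size at most $2d/3$. Their contribution is thus at most $2d^2/9$. Hence $T_o\le T/2+d^2/9$, and (iii) follows from (4.1).

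Add (i), (ii) and (iii) with the coefficients $0.476$, $0.474$ and $0.05$. Up to a factor $1+O(1/d)$, we obtain
$$\frac{w(f)}d\le0.37456\,u+0.369\,r+0.237\frac B{d^2}+0.499\frac\beta{d^2}.$$
Each coefficient is strictly smaller than the one required. ∎

### 4.4. End of the proof of Proposition 4.1

The first inequality is contained in Lemma 4.2. For the second, Lemma 4.4 allows us to apply Lemma 4.3 with
$$\lambda=\frac{8}{3\cdot0.999\,d},\qquad \mu=\frac{2B+4\beta}{3d^2}.\qquad∎$$

## 5. Proof of Theorem 1.3

### 5.1. Large degenerations

Over a disc containing $n$ branch points there are at most $d$ pieces, and they satisfy $\sum2\rho\ge n-d$. By (3.1), the sum $\sum(2\rho-4p)$ over these pieces is at least $\max(0,n-5d)$. So for large $d$,
$$4\langle p\rangle+0.999\,B\le2I\le\gamma.$$
Proposition 3.1 now gives
$$\frac\Xi2+0.999\,\frac B8\le\frac58\gamma.\tag{5.1}$$
Adding the second inequality of Proposition 4.1, we get
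$$\frac\Xi2+\frac\Phi{2d}\le\gamma+\frac\beta4-\frac{\gamma+\beta}{4000}.$$
In particular $\Xi$, $\delta/d$ and $b/d$ are $O(\gamma+\beta)$. By (2.4), for large $d$,
$$a-(1+\varepsilon_d)b\ \ge\ \frac{\gamma+\beta}{5000}.$$

This proves the theorem when $\gamma+\beta\ge5000$. We assume from now on that $\gamma+\beta<5000$. Since $h\le\delta/6$, we then have $a=O(d)$.

### 5.2. Twisted valuations

We show that $v$ is untwisted. Use the coordinates of §2.1, before the generic change. The coefficient of the monomial $x^{\mathbf m}$, in $f$ and in each of its logarithmic derivatives along $Y$, lies in $\pi^{w\cdot\mathbf m}\kappa((\pi))$. These derivatives and $\mathfrak{gl}_3\cdot f$ generate $W$. Hence
$$a\ge\sum_{\mathbf m}\{w\cdot\mathbf m\}-9,$$
where the braces denote the fractional part.

Suppose that some $w_i-w_j$ is at distance at least $1/10d$ from $\mathbb Z$. Along each row of length at least $d/2$ in the corresponding direction, the fractional parts have mean bounded below by a positive constant.

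Otherwise we may change the $w_i$ modulo $\mathbb Z$ so that $w\cdot\mathbf m$ varies by less than $1/2$ over all monomials. This function then takes one and the same integer value on the monomials of $\bar f$. By semi-stability it takes that value at the barycentre too. If it is not constant, a fixed proportion of the fractional parts exceed $1/2$.

So a twisted valuation has $a\ge cd^2$, with $c>0$ absolute. This contradicts $a=O(d)$.

### 5.3. Small degenerations

Now $f=\bar f+O(\pi)$. Assume that $\bar C$ is singular. Let $m$ be its maximal multiplicity. Let $d'$ be the degree of the reduced curve, and $\mu_0$ the sum of its Milnor numbers.

The pair $(\mathbb P^2,\frac1m\bar C)$ is log canonical, so Lemma 4.3 applies with $\lambda=1/m$ and $\mu=0$. For $c<1$, the set $N_c$ is comparable with a tube about $\bar C$. The classes bounding in it therefore span a space of dimension at least
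$$n=(d-1)^2-(d'-1)^2+\mu_0\ \ge\ (m-1)^2.$$
Lemmas 4.2 and 4.3 give $\gamma\ge n/2m\ge\sqrt n/4$ and $\gamma\ge\Phi/2m$.

Hence $n$ and $\Phi$ are bounded by absolute constants. For large $d$, it follows that $\bar C$ is reduced, that $\beta=0$, and that $\mu_0$ and $b$ are bounded. Also $S$ is then a versal deformation of all the singularities of $\bar C$ simultaneously. It suffices to prove that $a-b\ge9/8$, outside the excluded case.

*Suppose $m\ge3$.* We apply (1.1) to the two lattices $W/Of\subset H_3$ of $(S\otimes O)/Of$, and keep only the range $0<z<1$.

As $W$ is defined over $\kappa[[\pi]]$, the space $W_z$ is the tangent space of the variety swept out by $\bar f$. Its codimension is at least $\sum_o\tau^{es}_o$, the codimension of the equisingular stratum.

The kernel of $H_3\otimes\kappa\to H^0(\bar C,\mathcal O(d))$ consists of the forms supported on contracted components. Its dimension is $\sum_o(\delta_o-r_o+1)$. Here $\delta_o$ is the genus defect at $o$ and $r_o$ is the number of branches.

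By [13], §II.2,
$$\tau_o^{es}=\sum\frac{m_i(m_i+1)}2-\#\{\text{free points}\}-1.$$
The sum runs over the points blown up in the minimal embedded resolution, and $o$ counts as free. The multiplicities of a branch of multiplicity $e$ at its satellite points add up to $e-1$. Hence $\tau_o^{es}-\delta_o\ge(m_o-2)+(m_o-r_o)$.

We obtain $\gamma\ge\sum_o(2m_o-3)\ge3$. By (2.4) and (5.1), $a-b\ge\frac38\gamma\ge\frac98$.

*Suppose $m=2$.* The versal deformations have the form $y^2=P_o(x)$, and $\delta=\sum v(\operatorname{Disc}P_o)$. On the space of roots of the $P_o$, which has dimension $\mu_0$, choose linear coordinates $u_i$ that diagonalize the Galois action.

The Jacobian of the map from roots to coefficients is the square root of the discriminant. Therefore $a\ge\delta/2+\sum v(u_i)$. The $v(u_i)$ are positive. Their classes modulo $\mathbb Z$ are symmetric under change of sign, because the action is real. So $\sum v(u_i)\ge\mu_0/2$, and
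$$a-b\ge\frac{\mu_0}2+2h.$$

This suffices if $\mu_0\ge3$. For a single cusp $y^2=x^3+c_1x+c_2$, the form $dx/y$ shows that $h\ge\min(v(c_1)/4,v(c_2)/6)\ge1/6$, which suffices again. There remain the curves with at most two nodes. ∎

## 6. Determinants and proof of Theorem 1.1

### 6.1. The functions $G$

We use the following homogeneous bundles $\mathcal E$ of slope $(d-3)/2$:

- for odd $d$, the bundles $\mathcal O(\frac{d-3}2)$ and $\mathcal End_0(T)(\frac{d-3}2)$;
- for even $d$, the bundle $\Omega^1(\frac d2)$.

If $k$ is the rank, then $\chi(\mathcal E)=\chi(\mathcal E(-d))=k(d^2-c)/8$, with $c=1,9,4$ respectively.

Let $\eta$ be a torsion line bundle on the smooth curve $C=\{f=0\}$. Since $\chi(\mathcal E\otimes\eta)=0$, the line $\det R\Gamma(C,\mathcal E\otimes\eta)^{-1}$ has a canonical section. By Deligne's Riemann–Roch isomorphism [9], a power of this line is identified with the same power of
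$$\det R\Gamma(C,\mathcal E)^{-1}=\det R\Gamma(\mathcal E(-d))\otimes\det R\Gamma(\mathcal E)^{-1},$$
which is constant.

The $k$-th root of the section is thus a function $G(f,\eta)$, some power of which is single-valued. It is invariant under $\mathrm{SL}_3$ and homogeneous of degree $-(d^2-c)/8$ in $f$. In rank one, this is the section of the determinant bundle studied in [18].

**Lemma 6.1.** *For every degeneration as in §2, $v(G)\ge-b/4$.*

*Proof.* Extend $\eta$ to a line bundle on $\mathcal C$. It is $\mathbb Q$-linearly equivalent to a vertical $\mathbb Q$-divisor $F$, and the canonical section is regular for $\varphi^*\mathcal E\otimes\eta$.

By duality and §2.2, the cone of $\mathcal O_{\{f=0\}}\to R\varphi_*\mathcal O_{\mathcal C}$ has Hilbert polynomial $n\beta/2-h$. Riemann–Roch and Lemma 2.2 then give
$$v(G)\ge-h+\frac{(d-3)\beta}4+\frac{F^2+F\cdot J}2=-\frac b4+\frac{\delta'}8+\frac12\Big(F+\frac J2\Big)^2.$$

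We may change $F$ by an integral vertical divisor, and by any rational multiple $u$ of the fibre. Replace the coefficients of $F+J/2$ by the fractional parts of their translates by $u$. Suppose that the jump at a node is $\theta$ modulo $\mathbb Z$, with $0\le\theta<1$. Then the square of the new jump has mean $\theta(1-\theta)\le1/4$ as $u$ varies. So for some $u$ we have $-(F+J/2)^2\le\delta'/4$. ∎

**Lemma 6.2.** *Let $\ell$ be prime. On each component of $M(d,\mathbb Z/\ell)$, one of the functions $G$ is not identically zero.*

*Proof.* By Beauville's description of the monodromy [4], the space is irreducible unless $\ell=2$ and $d$ is odd. In that case there are two components, distinguished by the parity of $\theta=\eta(\frac{d-3}2)$.

Let $\ell$ be odd, and take $\mathcal E$ of rank $k\le2$. On the normalization of a general rational nodal curve of degree $d$, it becomes $\mathcal O(g-1)^k$. For even $d$, one sees this by parametrizing the curve by the minors of a $2\times3$ matrix of binary forms of degree $d/2$.

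The determinant section is then a non-zero polynomial of degree at most 2 in each of the $g$ gluing parameters of $\eta$. So it is non-zero at some point of $\mu_\ell^g$. This point is not the origin, because $\mathcal E$ has sections, and it deforms to the nearby smooth curves.

For $\ell=2$ we use the symmetric resolutions ([5], §4; [18], §4).

If $d$ is even, a general $\eta(\frac d2-1)$ is the cokernel of a map $\mathcal O(-2)^{d/2}\to\mathcal O^{d/2}$. Both $\Omega^1(1)$ and $\Omega^1(-1)$ are acyclic, so $G\ne0$.

If $d$ is odd and $\theta$ is even, then $h^0(\theta)=0$ in general.

A general odd $\theta$ is the cokernel of a general symmetric map
$$\mathcal O(-2)^{d-3}\oplus\mathcal O(-3)\to\mathcal O(-1)^{d-3}\oplus\mathcal O.$$
Let $\sum x_iA_i$ be its linear block. The bundle $\mathcal End_0(T)$ and its twist by $-3$ are acyclic. Its twists by $-2$ and $-1$ have only an $H^1$, of dimension 3, and multiplication by linear forms between these two spaces is the vector product.

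So the cohomology of $\mathcal End_0(T)\otimes\theta$ is computed by the matrix $\sum K_i\otimes A_i$, where $(K_i)$ is a basis of $\mathfrak{so}_3$. This matrix is invertible when $(A_i)$ is a basis of the symmetric $2\times2$ matrices: it is then equivalent to the Casimir tensor on $\mathbb C^3\otimes\mathbb C^2$. Since $d-3$ is even, taking direct sums shows that it is invertible for general $A_i$. ∎

### 6.2. End of the proof of Theorem 1.1

For $|A|\le2$, unirationality follows from the resolutions just used.

A group of order at least 3 contains $\mathbb Z/\ell$ for an odd prime $\ell$, or $\mathbb Z/4$, or $(\mathbb Z/2)^2$. A variety that is generically finite and dominant over a variety of general type is of general type. It therefore suffices to treat these three groups.

Let $Y$ be a component, and let $\mathcal Y$ be the normalization of $S$ in the corresponding covering. In the three cases put, respectively,
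$$\mathbf G=G(\eta),\qquad \mathbf G=G(2\eta),\qquad \mathbf G=\prod_{\eta\ne0}G(\eta)^{1/3},$$
with the bundles given by Lemma 6.2.

Let $s=4(1+\varepsilon_d)$, and let $\Omega$ be the constant volume form on $S$. The form $\mathbf G^s\Omega$ has negative degree, because
$$s\,\frac{d^2-9}8>\frac{(d+1)(d+2)}2.$$
Write this degree as $-n_0$. For divisible $n$, and for every $\mathrm{SL}_3$-invariant polynomial $P$ of degree $nn_0$, the form $P\cdot(\mathbf G^s\Omega)^{n}$ is invariant under $\mathrm{GL}_3$. Contracting it with the vector fields of $\mathfrak{gl}_3$ gives a rational $n$-canonical form $\omega_P$ on $Y$.

The ratios of the $\omega_P$ define a generically finite map for large $n$. It remains to see that $\omega_P$ is regular along every divisorial valuation $v$ of $\mathbb C(Y)$.

By the definition of $W$, the order of $\omega_P$ along $v$ is
$$v(P(f))+n\big(a+s\,v(\mathbf G)-1\big).$$
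By Lemma 6.1 this is at least $n\big(a-(1+\varepsilon_d)b-1\big)$. It is non-negative by Theorem 1.3, unless $v$ is untwisted and $\bar C$ has at most two nodes.

In that last case the valuation is centred at a smooth point of $\mathcal Y$. Indeed, the vanishing cycles are part of a basis of homology, so the stabilizer of the level structure in the local monodromy group is a product. It is therefore enough to check that $\mathbf G^s\Omega$ is regular in codimension one on $\mathcal Y$.

Consider a divisor over the discriminant, with ramification index $e$. Along it $\Omega$ vanishes to order $e-1$, and each $G$ has a pole of order at most $e/8$. There is no pole if the torsion point concerned is invariant under the local monodromy, since it then extends to a torsion line bundle.

- If $e=1$, there is no pole.
- If $e\ge3$, then $e-1-es/8>0$.
- If $e=2$ and $A=\mathbb Z/4$, then $2\eta$ is invariant.
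- If $e=2$ and $A=(\mathbb Z/2)^2$, then one of the three points is invariant, and the order is at least $1-s/6>0$.

This completes the proof. ∎

Corollary 1.2 follows. A variety of general type is not uniruled, and on the Galois closure the differences of the theta-characteristics give all the points of order two.

**Question 6.3.** What is the smallest possible $d_0$? Does the theorem also hold for the $r$-th roots of the canonical bundle, with $r\ge3$, that are not obtained from $\mathcal O(1)$, from points of order two or from theta-characteristics?

## References

[1] S. S. Abhyankar and T. T. Moh. Embeddings of the line in the plane, *J. reine angew. Math.* **276** (1975).

[2] M. Baker, S. Payne and J. Rabinoff. On the structure of non-archimedean analytic curves, *Contemp. Math.* **605** (2013).

[3] I. Bauer and F. Catanese. The rationality of certain moduli spaces of curves of genus 3, *Progr. Math.* **282** (2010).

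[4] A. Beauville. Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections complètes, *Lecture Notes in Math.* **1194** (1986).

[5] A. Beauville. Determinantal hypersurfaces, *Michigan Math. J.* **48** (2000).

[6] S. A. Broughton. Milnor numbers and the topology of polynomial hypersurfaces, *Invent. math.* **92** (1988).

[7] F. Catanese. Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications, *Invent. math.* **63** (1981).

[8] A. Chiodo, D. Eisenbud, G. Farkas and F.-O. Schreyer. Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\overline{M}_g$, *Invent. math.* **194** (2013).

[9] P. Deligne. Le déterminant de la cohomologie, *Contemp. Math.* **67** (1987).

[10] A. C. Dixon. Note on the reduction of a ternary quantic to a symmetrical determinant, *Proc. Camb. Phil. Soc.* **11** (1902).

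[11] M. Enokizono. Slope equality of plane curve fibrations and its application to Durfee's conjecture, arXiv:1704.08806.

[12] G. Farkas and K. Ludwig. The Kodaira dimension of the moduli space of Prym varieties, *J. Eur. Math. Soc.* **12** (2010).

[13] G.-M. Greuel, C. Lossen and E. Shustin. *Introduction to singularities and deformations*, Springer (2007).

[14] J. Harris and D. Mumford. On the Kodaira dimension of the moduli space of curves, *Invent. math.* **67** (1982).

[15] J. Kollár, K. Smith and A. Corti. *Rational and nearly rational varieties*, Cambridge University Press (2004).

[16] T. Mordant. Pencils of projective hypersurfaces, Griffiths heights and geometric invariant theory I, arXiv:2506.15334.

[17] D. Mumford. Theta characteristics of an algebraic curve, *Ann. scient. Éc. Norm. Sup.* **4** (1971).

[18] C. Sorger. Groupe de Picard de la variété des thêta-caractéristiques des courbes planes, arXiv preprint (1994).

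[19] A. N. Varchenko. A lower bound for the codimension of the stratum $\mu=$ const in terms of the mixed Hodge structure, *Moscow Univ. Math. Bull.* **37** (1982).
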